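\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SLPN}{\mathsf{SLPN}}
\newcommand{\Var}{\operatorname{Var}}

\title{Sparse LPN and the Spectral Barrier for Coloring and\\ Independent Set in Ultra-Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if sparse learning parity with noise (LPN) over small fields is hard, then for every large constant $d$, no polynomial-time algorithm certifies that $G\sim G(n,d/n)$ has independence number below $\frac{n}{4\sqrt d}$, or chromatic number above $C\sqrt d$. Here $C$ is an absolute constant. Eigenvalue certificates match both bounds up to constant factors. The same holds for random $d$-regular graphs.

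Earlier lower bounds either concerned specific algorithms, such as Sum-of-Squares, or assumed that a particular planted graph looks random. We derive the existence of such a planted graph from an assumption about noisy linear equations.

Our main technical result is that sparse LPN implies the hardness of the planted constraint satisfaction problem of \emph{every} linear code with dual distance at least three, however low its rate. We apply this to the code of lines over a field of size about $\sqrt d$. A hybrid argument then rewires the edges of a random graph repeatedly, each time under a fresh secret, until the graph has the required coloring.
\end{abstract}

\tableofcontents

\section{Introduction}

For a large constant $d$, the random graph $G(n,d/n)$ has independence number about $\frac{2n\log d}{d}$ and chromatic number about $\frac{d}{2\log d}$ \cite{Fri90,Luc91}. The bounds that we know how to \emph{certify} efficiently are much weaker. Eigenvalues and the Lov\'asz theta function prove $\alpha(G)\le O(n/\sqrt d)$ and $\chi(G)\ge\Omega(\sqrt d)$ \cite{FO05,CO05}. Whether any polynomial-time algorithm does asymptotically better is a long-standing question.

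\paragraph{Lower bounds for specific algorithms}
Kothari, Potechin and Xu \cite{KPX24} proved that degree-$D$ Sum-of-Squares (SoS) cannot certify $\alpha(G)\le o\big(n/(\sqrt d\,D^4)\big)$ in the \emph{ultra-sparse} regime, where $d$ is constant. Their work builds on \cite{JPRTX21}, which needs $d$ to be at least polylogarithmic. An SoS lower bound for coloring denser random graphs appears in \cite{PX25}. Such results are unconditional, but they say nothing about algorithms outside the hierarchy.

\paragraph{Quiet planting}
To rule out all efficient algorithms, it suffices to exhibit a graph that has a good coloring and cannot be told apart from a random graph. This idea goes back to \cite{KZ09}. Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW21} and Kunisky and Yu \cite{KY24} proposed such graphs and showed that they would make the eigenvalue bounds asymptotically optimal on random regular graphs. That these graphs look random is a conjecture, supported by lower bounds for restricted tests \cite{BBKMW21,KY24,Yu26}.

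\paragraph{Why not a reduction?}
One would rather start from an established assumption. Feige \cite{Fei02} and Alekhnovich \cite{Ale03} derived hardness of approximation from random formulas and noisy sparse linear equations, but their reductions do not output uniformly random graphs. There is a basic mismatch to overcome. Noisy equations are hard because no two variables are correlated. A planted independent set consists entirely of correlations between the two ends of an edge.

\paragraph{This work: planting with many fresh secrets}
We overcome the mismatch in two steps. First, we turn sparse equations into constraints in which many variables are determined by very few hidden values, while any two remain independent. Second, we use these constraints in a sequence of rounds. Each round treats all earlier secrets as public and enlarges the independent set slightly.

\subsection{Our results}

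Distinguishers are families of polynomial-size circuits. We write $X_n\approx Y_n$ if every distinguisher has advantage $o(1)$ between $X_n$ and $Y_n$. An event holds with high probability (w.h.p.) if it has probability $1-o(1)$. An \emph{$\eta$-noise} symbol is $0$ with probability $1-\eta$ and is otherwise uniform in $\F_q\setminus\{0\}$.

\begin{definition}[Sparse LPN]
An instance in dimension $M$ consists of $m$ pairs $(a_i,b_i)$. The $a_i\in\F_q^M$ are independent uniform vectors with exactly $k$ nonzero entries. In the \emph{planted} case $b_i=\langle a_i,s\rangle+e_i$, for a uniform secret $s\in\F_q^M$ and independent $\eta$-noise symbols $e_i$. In the \emph{null} case the $b_i$ are independent and uniform.
\end{definition}

\begin{assumption}[$\SLPN(q)$]
For all constants $\eta,\gamma>0$ there are infinitely many constants $k$ such that, as $M\to\infty$, the planted and null cases with $m=\lfloor M^{(1/2-\gamma)k}\rfloor$ are indistinguishable.
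\end{assumption}

For $q=2$ this is the noisy $k$-XOR problem. The usual conjecture is stronger: it asserts hardness for every $k\ge3$ whenever $m$ is polynomially smaller than $M^{k/2}$ (see \cite{BRT25}). Sparse LPN over larger fields is also a common cryptographic assumption \cite{DIJL23,RVV24}. The threshold $M^{k/2}$ is supported by SoS lower bounds over every finite field \cite{KMOW17,KM25} and by low-degree lower bounds \cite{BBTV25}. We use uniformly random equations only, so the easy instances on specially designed expanders \cite{BLRS26} do not affect the assumption.

\begin{theorem}[Main result]\label{thm:main}
There are absolute constants $d_0$ and $C$ for which the following holds. Assume $\SLPN(q)$ for every prime $q$, or for every power of two $q$. Fix an integer $d\ge d_0$, and let $\mathcal G_n$ be either $G(n,d/n)$ or the uniformly random $d$-regular graph. Then there is an efficiently samplable distribution $\mathcal P_n\approx\mathcal G_n$ on simple $n$-vertex graphs such that $G\sim\mathcal P_n$ satisfies w.h.p.
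\[
\alpha(G)\ge\frac{n}{4\sqrt d}\qquad\text{and}\qquad\chi(G)\le C\sqrt d .
\]
\end{theorem}

A \emph{certifier} for a graph property is an algorithm that never accepts a graph without that property. A certifier for either property below accepts $\mathcal P_n$ with probability $o(1)$, so we obtain:

\begin{corollary}
Under the same assumption, every polynomial-time certifier for $\alpha(G)<\frac{n}{4\sqrt d}$, or for $\chi(G)>C\sqrt d$, accepts $G\sim\mathcal G_n$ with probability $o(1)$.
\end{corollary}

Thus the degree at which $k$-colorability can be efficiently refuted is $\Theta(k^2)$, although $k$-colorings cease to exist at degree $\Theta(k\log k)$.

\begin{remark}[What is not proved]
We do not obtain the sharp constant. On regular graphs, Hoffman's bound certifies $\alpha(G)\le(2+o_d(1))n/\sqrt d$, which is a factor of $8$ above our bound. Our $\mathcal P_n$ is not the stochastic block model, and we make no claim about detection in that model. The proof uses fields of size up to $O(\sqrt d)$, and we do not know how to derive Theorem~\ref{thm:main} from $\SLPN(2)$ alone.
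\end{remark}

The binary assumption does suffice for the bipartite analogue of independent set. In $\mathcal G_n$, two equal-sized disjoint sets with no edge between them have size $O(n\log d/d)$, while the expander mixing lemma certifies only $O(n/\sqrt d)$.

\begin{theorem}[The mixing lemma cannot be improved efficiently]\label{thm:binary}
Assume $\SLPN(2)$ and let $d\ge d_0$. There is an efficiently samplable $\mathcal P_n\approx\mathcal G_n$ whose samples w.h.p.\ contain two disjoint sets of size at least $\frac{n}{7\sqrt d}$ with no edge between them.
\end{theorem}

\paragraph{Sparse LPN is as hard as it gets for linear codes}
Both theorems rest on a general reduction. Call a linear code $\cC\subseteq\F_q^K$, $K\ge2$, \emph{pairwise independent} if any two coordinates of a uniform codeword are independent and uniform. Equivalently, its dual distance is at least three.

\begin{definition}[Planted code problem]
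Let $q$ divide $N$. An instance consists of $n$ tuples in $[N]^K$. In the \emph{null} case they are independent and uniform. In the \emph{planted} case, first draw a uniform map $x:[N]\to\F_q$ whose fibers have equal size. Then generate each tuple $z$ independently: draw a uniform $c\in\cC$ and independent $\eta$-noise symbols $e_1,\dots,e_K$, and choose each $z_j$ uniformly from $x^{-1}(c_j+e_j)$.
\end{definition}

\begin{theorem}[Hardness for all pairwise independent codes]\label{thm:code}
Assume $\SLPN(q)$. For every pairwise independent linear code $\cC$ over $\F_q$ and every $\eta>0$, there are $\delta>0$ and $N=N(n)=O(n^{1-\delta})$ such that the planted and null cases of the planted code problem are indistinguishable.
\end{theorem}

Pairwise independence is a known source of hardness in the worst case \cite{AM09,Cha16}, and for restricted algorithms on random instances \cite{FPV18,KMOW17}. Theorem~\ref{thm:code} can be read as an average-case counterpart of Chan's theorem \cite{Cha16}. The familiar reduction between planted CSPs and noisy XOR goes in the other direction: it solves a CSP using an XOR algorithm \cite{FPV18,GHKM23}. Reductions among sparse linear equation problems are studied in \cite{BBTV25,BH26}.

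\paragraph{Organization}
Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:code} proves Theorem~\ref{thm:code}. Section~\ref{sec:step} embeds one planted code instance in a random graph, and Section~\ref{sec:wrap} repeats that step to prove Theorems~\ref{thm:main} and~\ref{thm:binary}. Standard facts about random graphs are in Appendix~\ref{app}.

\subsection{Proof plan}

We build a chain of random multigraphs
\[
G_0\approx G_1\approx\dots\approx G_T ,
\]
where $G_0$ is a configuration model and $T$ depends only on $d$. For each $t$ we give a procedure that maps a null instance of the planted code problem to $G_t$ and a planted instance to $G_{t+1}$. Finally we condition $G_T$ on being simple.

\section{Overview of the planting procedure}\label{sec:overview}

This section is informal and is not used in the proofs.

\paragraph{Warm up: trading old vertices for new ones}
Suppose we know an independent set $I$ of density $\rho$, and every other vertex has at most $q$ neighbors in $I$. Give each $u\in I$ a secret value in $\F_q$, and remove $u$ from $I$ if that value is $0$. An outside vertex can now join $I$ if all its neighbors in $I$ were removed. In a random graph this has probability about $q^{-\rho d}$, which is useless.

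Now rewire the edges so that the values seen by each outside vertex lie on a random line $j\mapsto g_0+jg_1$. Any two of these values are still independent, so the rewiring is a planted code instance and cannot be detected. However, the line is identically zero with probability $q^{-2}$. Hence the density changes as
\[
\rho\ \longmapsto\ \Big(1-\frac1q\Big)\rho+\frac1{q^2},
\]
and tends to $1/q$. The requirement $\rho d\le q$ allows $q\approx\sqrt d$. For this $q$, the new vertices span a graph of degree $d/q^2=O(1)$, so conflicts among them cost only a constant factor.

\paragraph{Reusing the edges}
We need about $q$ rounds, and the same edge is rewired in many of them. We therefore keep the following invariant: given all past secrets, the graph is a uniformly random matching of half-edges within boundedly many blocks. A new round only splits the blocks further.

\paragraph{Finding lines in sparse equations}
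Every three points on a line satisfy a linear relation. A random sparse system has no such dense cluster of relations, so we create one from partial overlaps.

Treat tuples of variables as single variables, as in tensor unfolding. Slightly less than half of each equation names a \emph{terminal}, and the rest is an \emph{address}. Since $m$ is close to $M^{k/2}$, there are many more equations than terminals, and the occupied addresses are fairly dense among all addresses. We can therefore find many $K$-tuples of equations whose addresses overlap in a prescribed pattern. The pattern forces the hidden address values to form a codeword. It is modeled on the hypergraph encoding of arithmetic progressions, in which each term omits one coordinate \cite{FR02}. The search never looks at the terminals, so they stay uniformly random.

\section{From sparse LPN to planted codes}\label{sec:code}

We prove Theorem~\ref{thm:code}. For $j\in[K]$ let
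\[
\Gamma_j=\{c\in\cC:c_j\ne0\},\qquad \Gamma=\cC\setminus\{0\},\qquad r=|\Gamma_j|=(1-1/q)|\cC|,\qquad R=|\Gamma| .
\]
By pairwise independence the sets $\Gamma_j$ are distinct. So any union of two or more of them has size at least $r+1$. The union of all of them is $\Gamma$.

\subsection{Terminals and addresses}

Put $\gamma=1/(24rK)$, and take $k\ge8Kr^2$ from the assumption for this $\gamma$ and $\eta$. Set
\[
\ell=\lceil(1/2+2\gamma)k/r\rceil,\qquad \ell'=k-r\ell ,\qquad M=\big\lceil n^{1/((1/2-3\gamma/2)k)}\big\rceil .
\]
Then $1\le\ell'\le(1/2-2\gamma)k$. Choose disjoint groups of $M_0=\lfloor M/(R\ell+\ell')\rfloor$ coordinates, one group for each pair in $(\Gamma\times[\ell])\cup(\{*\}\times[\ell'])$. Write $s_{c,i}(\cdot)$ and $s_{*,i}(\cdot)$ for the parts of the secret in these groups. Define two hidden tables:
\[
t(u)=\sum_{i\le\ell'}s_{*,i}(u_i)\quad\big(u\in[M_0]^{\ell'}\big),\qquad
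y_c(w)=\sum_{i\le\ell}s_{c,i}(w_i)\quad\big(w\in[M_0]^{\ell}\big).
\]
Let $L=M_0^\ell$, and identify $[M_0]^\ell$ with $[L]$.

\begin{definition}[Type of an equation]
An equation has \emph{type} $j$ if it has one variable with coefficient $1$ in each group $(*,i)$, and one variable with coefficient $c_j$ in each group $(c,i)$ with $c\in\Gamma_j$. These are all $k$ of its variables. They specify a \emph{terminal} $u\in[M_0]^{\ell'}$ and an \emph{address} $w\in[L]^{\Gamma_j}$.
\end{definition}

In the planted case, the right-hand side of an equation of type $j$ is
\begin{equation}\label{eq:rhs}
b=t(u)+\sum_{c\in\Gamma_j}c_j\,y_c(w_c)+e .
\end{equation}
The types are mutually exclusive. Each has probability $M_0^k/\big(\binom Mk(q-1)^k\big)$, which is at least some constant $2\pi_0>0$. So w.h.p.\ there are at least $m_1=\lfloor\pi_0m\rfloor$ equations of each type, and we retain the first $m_1$. Given the types, all terminals and addresses are independent and uniform.

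Let $p=m_1/L^r$. Since $(1/2+2\gamma)k\le r\ell<(1/2+2\gamma)k+r$, we have $p=O(M^{-3\gamma k})$ and $p=\Omega(M^{-3\gamma k-r})$. Also $\ell\ge\frac k{2r}$, $3\gamma kK=\frac k{8r}$ and $rK\le\frac k{8r}$. Therefore
\begin{equation}\label{eq:dense}
p\to0\qquad\text{and}\qquad Lp^K=\Omega\big(M^{k/(4r)}\big)\to\infty .
\end{equation}

\subsection{Finding many disjoint frames}

\begin{definition}[Frame]
A \emph{frame} is a $K$-tuple of retained equations, one of each type, whose addresses are restrictions of a single $w\in[L]^\Gamma$.
\end{definition}

\begin{lemma}\label{lem:frames}
There is a polynomial-time procedure that reads only the addresses and w.h.p.\ finds $n$ frames, no two of which share an equation.
\end{lemma}

\begin{proof}
A fixed $K$-tuple is a frame with probability $L^{R-rK}$. So the expected number of frames is $L^Rp^K=m_1F$, where $F=L^{R-r}p^{K-1}$. By \eqref{eq:dense}, $F\to\infty$.

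Condition on a given tuple being a frame, and on its addresses. Fix a nonempty $J\subsetneq[K]$ and put $r_J=|\bigcup_{j\in J}\Gamma_j|$. Consider frames that share exactly the equations in positions $J$ with the given one. There are $L^{R-r_J}$ choices for their $w$, so their expected number is at most
\[
L^{R-r_J}\,p^{K-|J|}.
\]
If $|J|=1$, this equals $F$. If $|J|\ge2$, it is at most $L^{R-r-1}=F/(Lp^{K-1})\le F$. Thus a frame meets at most $2^KF$ other frames in expectation.

List all frames, which takes time $m_1^{O(K)}$, and keep each independently with probability $1/(F\log M)$. Let $X$ be the number kept. Let $X'$ be the number of ordered pairs of distinct kept frames that share an equation. Then
\[
\E X=\frac{m_1}{\log M},\qquad \E X'\le\frac{2^K}{\log M}\,\E X .
\]
Tuples with no common equation are independent, so $\Var X\le\E X+\E X'$. By the Chebyshev and Markov inequalities, w.h.p.\ $X-X'\ge m_1/(2\log M)$. At least $X-X'$ kept frames meet no other kept frame. Finally, $m_1/(2\log M)\ge n$ for large $n$, because $m_1=\Theta(M^{(1/2-\gamma)k})$ and $n\le M^{(1/2-3\gamma/2)k}$.
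\end{proof}

\subsection{Wrapping up the reduction}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let the variable set be $[M_0]^{\ell'}\times\F_q$. Its size is
\[
N=O\big(M^{(1/2-2\gamma)k}\big)=O(n^{1-\delta}),\qquad \delta=\gamma/(1-3\gamma).
\]
Take the $n$ frames from Lemma~\ref{lem:frames}. For a frame with terminals $u_j$ and right-hand sides $b_j$, draw a fresh uniform $c'\in\cC$ and output the tuple
\[
z_j=(u_j,\ b_j+c'_j),\qquad j\in[K].
\]
Condition on the types, the addresses, the chosen frames and the secret. The terminals are still independent and uniform, and different frames use different equations. In the null case the $b_j$ are uniform as well, so the output is a null instance.

In the planted case, define $x(u,a)=a-t(u)$. Each fiber of $x$ contains exactly one element for each $u$. For a frame with common address $w$, the vector $c^\circ=\sum_{c\in\Gamma}y_c(w_c)\,c$ lies in $\cC$. By \eqref{eq:rhs},
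\[
x(z_j)=(c^\circ+c')_j+e_j .
\]
The codeword $c^\circ+c'$ is uniform, independently for each frame. Given this codeword and the noise, the $z_j$ are independent and uniform in their fibers, since the $u_j$ are. Relabeling the variables by a uniform bijection to $[N]$ makes $x$ a uniform map with equal fibers. So the output is a planted instance.

The reduction fails with probability $o(1)$, and $n\le M^{O(1)}$. A distinguisher with constant advantage for infinitely many $n$ would therefore contradict $\SLPN(q)$.
\end{proof}

\section{Planting one code in a random graph}\label{sec:step}

\subsection{Templates and states}

\begin{definition}[Template]
A \emph{template} $\cT$ is a set of half-edges, each attached to a vertex of $[n]$, partitioned into blocks $A_1,B_1,\dots,A_b,B_b$ with $|A_i|=|B_i|$. A \emph{completion} $\mu$ is a family of bijections $\mu_i:A_i\to B_i$. It defines a multigraph in which $h$ and $\mu_i(h)$ form an edge.
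\end{definition}

\begin{definition}[State]
A \emph{state} is an efficiently samplable random pair $(\cT,Z)$, where $\cT$ is a template with $O(1)$ blocks and $Z$ is side information. The \emph{graph of the state} comes from a completion that is uniform given $(\cT,Z)$. A state $(\cT',Z')$ \emph{extends} $(\cT,Z)$ if $Z'$ contains $(\cT,Z)$ and every completion of $\cT'$ is a completion of $\cT$. The extension is \emph{quiet} if the two graphs are indistinguishable.
\end{definition}

The distinguisher sees only the graph. A constant number of quiet extensions compose to a quiet extension. All vertex sets below are efficiently computable from the state.

We say that a template \emph{exposes} a vertex set $W$ if every block lies entirely on $W$ or entirely off $W$. In that case the template determines which half-edges lead to $W$. In particular, the number of edges from a given vertex to $W$ is the same in all completions, and remains so in all extensions.

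\begin{lemma}[Exposing is free]\label{lem:expose}
Given a state and $O(1)$ vertex sets, there is an extension that exposes these sets and whose graph has exactly the same distribution.
\end{lemma}

\begin{proof}
Draw a uniform completion $\mu$. Split each pair $(A_i,B_i)$ according to which of the sets contain each endpoint of the edge $\{h,\mu_i(h)\}$. The completions that produce a given split are exactly the completions of the split template. So $\mu$ is uniform among them, given the split.
\end{proof}

\begin{lemma}[Symmetry gives uniformity]\label{lem:sym}
Let $\mu:A\to B$ be a random bijection. Suppose its law is invariant under the permutations of $A$ that preserve each part of a partition $\{A^a\}$. Then, given the images $\mu(A^a)$, the restrictions of $\mu$ to the parts are independent uniform bijections.
\end{lemma}

\begin{proof}
Two bijections with the same images differ by such a permutation, so they are equally likely.
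\end{proof}

\subsection{The planting lemma}

\begin{lemma}[One round]\label{lem:plant}
Assume $\SLPN(q)$. Fix a pairwise independent linear code $\cC\subseteq\F_q^K$ and constants $\eta,\Delta>0$. Suppose a state exposes disjoint sets $I$ and $Y$ such that $I\cup Y$ induces maximum degree at most $\Delta$, and each vertex of $Y$ has at most $K$ edges to $I$. Then there is a quiet extension exposing sets $S\subseteq I$ and $U\subseteq Y$ such that w.h.p.:
\begin{enumerate}
\item $|S|=(1-1/q)|I|\pm o(n)$ and $|U|=|Y|/|\cC|\pm o(n)$;
\item at most $K\eta\,|Y|/|\cC|+o(n)$ vertices of $U$ have a neighbor in $S$;
\item $U$ spans at most $\Delta|Y|/(2|\cC|^2)+o(n)$ edges.
\end{enumerate}
\end{lemma}

Call a pair of blocks \emph{active} if one block lies on $Y$ and the other on $I$. Name them so that $A_i$ lies on $Y$, and call the half-edges of $A_i$ active too. At each $v\in Y$, give the active half-edges $h$ distinct positions $j(h)\in[K]$. Let $N=o(n)$ be as in Theorem~\ref{thm:code}.

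\begin{mdframed}[frametitle={Embedding procedure}]
The input is the state and an instance $(z^v)_{v\in[n]}$ of the planted code problem.
\begin{enumerate}
\item Draw a uniform map $\varphi:[n]\to[N]$. A half-edge at a vertex $u\in I$ \emph{offers} $\varphi(u)$.
\item An active half-edge $h$ at $v\in Y$ \emph{requests} $z^v_{j(h)}$.
\item For each active pair and each $z\in[N]$, choose a uniform maximum matching between the half-edges of $A_i$ that request $z$ and those of $B_i$ that offer $z$. Then match the remaining half-edges of $A_i$ and $B_i$ uniformly. Call these remaining half-edges \emph{leftover}.
\item Complete each inactive pair by a uniform bijection. Output the resulting multigraph.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Lemma~\ref{lem:plant}]
Condition on the state, and let $\mu$ be the completion produced by the procedure.

\emph{The null case.} The requests are independent and uniform. Given $\varphi$, the $\mu_i$ are therefore independent, and the law of each is invariant under all permutations of $A_i$. By Lemma~\ref{lem:sym}, $\mu$ is uniform. So the output is distributed as the graph of the given state.

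\emph{The planted case.} Let $x$ be the hidden map, and let $c^v$ and $e^v$ be the codeword and noise behind $z^v$. For an active $h$ at $v$, put $\tau(h)=c^v_{j(h)}+e^v_{j(h)}$. Add $x$, $\varphi$, $(c^v)$ and $(e^v)$ to the side information. The requests themselves are \emph{not} added.

Given this information, the requests are independent, and that of $h$ is uniform in $x^{-1}(\tau(h))$. So the $\mu_i$ are independent, and each active $\mu_i$ is invariant under the permutations of $A_i$ that preserve $\tau$. Split each active $A_i$ by the value of $\tau$, and split $B_i$ into the images of these parts. By Lemma~\ref{lem:sym}, $\mu$ is a uniform completion of the split template. We have thus defined an extension whose graph is the output of the procedure. The given state is efficiently samplable, so Theorem~\ref{thm:code} shows that this extension is quiet.

Define
\[
S=\{u\in I:x(\varphi(u))\ne0\},\qquad U=\{v\in Y:c^v=0\},
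\]
and expose both sets by Lemma~\ref{lem:expose}, using the same $\mu$. It remains to check the three bounds. Condition also on $x$.

\emph{Item 1.} The values $x(\varphi(u))$ are independent and uniform in $\F_q$, and the $c^v$ are independent and uniform in $\cC$. Apply Chebyshev's inequality.

\emph{Item 2.} We first bound the leftover half-edges. Fix an active pair, and let $a_z$ and $b_z$ count its requests and offers of $z$. Each request and each offer is uniform in $[N]$, so $\E a_z=\E b_z=|A_i|/N$. Both counts are sums of independent contributions from different vertices, bounded by $K$ and by $\Delta$ respectively. Hence $\Var a_z\le K|A_i|/N$ and $\Var b_z\le\Delta|A_i|/N$. The expected number of leftover half-edges in $A_i$ is
\[
\frac12\sum_{z\in[N]}\E|a_z-b_z|\le\frac12\big(\sqrt K+\sqrt\Delta\big)\sqrt{N|A_i|}=O(\sqrt{Nn})=o(n).
\]
There are $O(1)$ pairs, so w.h.p.\ only $o(n)$ half-edges are leftover.

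Now suppose that $v\in U$ has $e^v=0$ and no leftover half-edge. Then each neighbor $u\in I$ of $v$, reached by a half-edge $h$, satisfies $x(\varphi(u))=\tau(h)=0$. So $v$ has no neighbor in $S$. The events $\{c^v=0,\ e^v\ne0\}$ are independent and have probability at most $K\eta/|\cC|$. Item 2 follows.

\emph{Item 3.} Edges inside $Y$ belong to inactive pairs, so they are independent of $(c^v)$. There are at most $\Delta|Y|/2$ of them, and each one that is not a loop lies inside $U$ with probability $|\cC|^{-2}$. Since degrees are bounded, the number of such edges inside $U$ has variance $O(n)$ given the edges inside $Y$. As for loops, a pair of blocks on $Y$ creates at most $\Delta$ of them in expectation, because each half-edge of $B_i$ is matched to its own vertex with probability at most $\Delta/|B_i|$. So w.h.p.\ there are $o(n)$ loops.
\end{proof}

\section{Independent sets and colorings from the planting lemma}\label{sec:wrap}

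In this section we assume $\SLPN(q)$ for all primes or for all powers of two, except in the proof of Theorem~\ref{thm:binary}.

\subsection{Growing one independent set}

\begin{proposition}\label{prop:extract}
Let $\Delta\ge1024$ be a constant. Suppose a state exposes a set $W$ that induces maximum degree at most $\Delta$. Then there is a quiet extension with a set $I\subseteq W$ that is independent in every completion and w.h.p.\ satisfies
\[
|I|\ge0.28\,\frac{|W|}{\sqrt\Delta}-o(n).
\]
\end{proposition}

\begin{proof}
Choose an available field size $q\in[\sqrt\Delta,2\sqrt\Delta]$. Let
\[
\cC=\{(g_0+jg_1)_{j\in\F_q}:g_0,g_1\in\F_q\}.
\]
This code is pairwise independent, with $K=q$ and $|\cC|=q^2$. Put
\[
\eta=\frac1{100q},\qquad\theta=\frac{\Delta}{q^2}\in\Big[\frac14,1\Big],\qquad\kappa=0.99-\frac\theta2 .
\]
Start with $I=\emptyset$ and perform the following round $5q$ times.

Expose $I$. Let $Y$ consist of the vertices of $W\setminus I$ with at most $q$ edges to $I$, and expose $Y$. At most $\Delta|I|$ edges join $I$ to $W\setminus I$, so
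\[
|Y|\ge|W|-(1+\theta q)|I| .
\]
Apply Lemma~\ref{lem:plant} to obtain $S$ and $U$. Delete from $U$ every vertex with a neighbor in $S$. Also, for each pair $(A_i,B_i)$ with both blocks on $U$, delete every vertex that owns a half-edge of $A_i$. This removes one endpoint of each edge inside $U$. Let $I'$ be the union of $S$ and the surviving vertices of $U$. Then $I'$ is determined by the state and is independent in every completion. It replaces $I$ in the next round.

By the three items of Lemma~\ref{lem:plant}, w.h.p.
\begin{align*}
|I'|&\ge\Big(1-\frac1q\Big)|I|+\frac{|Y|}{q^2}\Big(1-q\eta-\frac\theta2\Big)-o(n)\\
&\ge(1-\nu)|I|+\frac{\kappa|W|}{q^2}-o(n),\qquad\text{where }\nu=\frac{1+\kappa\theta+\kappa/q}{q}.
\end{align*}
We have $\kappa\theta\le0.4901$ and $q\ge32$, so $1/q\le\nu\le1.53/q$. After $5q$ rounds, w.h.p.
\[
|I|\ge(1-e^{-5})\frac{\kappa|W|}{1.53\,q}-o(n)=\frac{(1-e^{-5})\,\kappa\sqrt\theta}{1.53}\cdot\frac{|W|}{\sqrt\Delta}-o(n).
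\]
As a function of $\sqrt\theta\in[1/2,1]$, the quantity $\kappa\sqrt\theta$ is concave, with endpoint values $0.4325$ and $0.49$. So the coefficient is at least $0.28$.
\end{proof}

\subsection{Wrapping up the main theorem}

Let $H$ be the set of vertices of degree above $1.1d$. Let $A'$ be the adjacency matrix after deleting all edges that touch $H$, and let $J$ be the all-ones matrix. For an absolute integer constant $C_0$, call a graph \emph{good} if
\[
|H|\le\frac n{3d^2},\qquad G[H]\text{ is $3$-degenerate},\qquad\Big\|A'-\frac dnJ\Big\|\le C_0\sqrt d .
\]
Goodness can be checked in polynomial time. In a good graph, every set $W$ disjoint from $H$ induces average degree at most
\begin{equation}\label{eq:mix}
d\,|W|/n+C_0\sqrt d .
\end{equation}
We use two standard facts, proved in Appendix~\ref{app}.

\begin{fact}\label{fact:config}
There is a state whose graph is simple with probability bounded away from $0$ and, conditioned on being simple, has law $\mathcal G_n$.
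\end{fact}

\begin{fact}\label{fact:good}
For suitable $C_0$ and all $d\ge d_0$, a sample from $\mathcal G_n$ is good w.h.p.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start from the state of Fact~\ref{fact:config}. Degrees are determined by the template, so $H$ is too. First expose $W=[n]\setminus H$ and apply Proposition~\ref{prop:extract} with $\Delta=1.1d$. Call the resulting independent set $I_0$. It stays independent in all later extensions. Next, run the following procedure, starting again from $W=[n]\setminus H$.

\begin{mdframed}[frametitle={Coloring procedure}]
For $i=0,1,\dots,\lceil\log_2\sqrt d\,\rceil-1$, put $\Delta_i=2(2^{-i}d+C_0\sqrt d)+1024$ and repeat the following $\lceil8\sqrt{\Delta_i}\,\rceil$ times.
\begin{enumerate}
\item Expose $W$. Let $W'$ be the set of vertices of $W$ with degree at most $\Delta_i$ inside $W$, and expose $W'$.
\item Apply Proposition~\ref{prop:extract} to $W'$ with $\Delta=\Delta_i$.
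\item Give the resulting independent set a new color and remove it from $W$.
\end{enumerate}
\end{mdframed}

Let $\mathcal P_n$ be the graph of the final state, conditioned on being simple.

\emph{Indistinguishability.} We made a constant number of quiet extensions, so the final multigraph is indistinguishable from the initial one. Simplicity is efficiently checkable. Its probability under the two distributions thus differs by $o(1)$ and is bounded away from $0$. Conditioning on it therefore preserves indistinguishability and all high-probability events, and can be done by rejection sampling. Hence $\mathcal P_n\approx\mathcal G_n$. Since goodness is also efficiently checkable, $G\sim\mathcal P_n$ is good w.h.p. From now on, assume that $G$ is good and that every application of Proposition~\ref{prop:extract} met its size bound.

\emph{Independence number.} We have $|[n]\setminus H|\ge0.99n$, so for large $n$,
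\[
|I_0|\ge\frac{0.28\cdot0.99}{\sqrt{1.1}}\cdot\frac n{\sqrt d}-o(n)\ge\frac n{4\sqrt d}.
\]

\emph{Chromatic number.} We show by induction that $|W|\le2^{-i}n$ at the start of phase $i$. Once $W$ is exposed, the degrees inside $W$ are the same in every later completion, including $G$. So \eqref{eq:mix} applies to it. Throughout phase $i$, the average degree in $W$ is at most $\Delta_i/2$, and hence $|W'|\ge|W|/2$.

While $|W|>2^{-i-1}n$, each repetition removes at least $0.14\cdot2^{-i-1}n/\sqrt{\Delta_i}-o(n)$ vertices. If this lasted for the whole phase, at least $1.12\cdot2^{-i-1}n-o(n)$ vertices would be removed, which leaves fewer than $2^{-i-1}n$. So the phase ends with $|W|\le2^{-i-1}n$.

After the last phase, $|W|\le n/\sqrt d$. By \eqref{eq:mix}, every subset of $W$ induces average degree at most $(1+C_0)\sqrt d$. So $W$ can be colored greedily with $(1+C_0)\sqrt d+1$ new colors. Four more colors suffice for $H$. The phases use
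\[
\sum_i\big\lceil8\sqrt{\Delta_i}\,\big\rceil=O\big(\sqrt d+d^{1/4}\log d\big)
\]
colors, so $\chi(G)\le C\sqrt d$ for an absolute constant $C$.
\end{proof}

\subsection{The binary case}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Choose $t$ with $\sqrt d\le2^t<2\sqrt d$ and put $K=2^t-1$. Let $\cC$ be the Hadamard code
\[
\{(\langle g,j\rangle)_{j\in\F_2^t\setminus\{0\}}:g\in\F_2^t\}.
\]
It is pairwise independent and has $|\cC|=K+1$.

Start from the state of Fact~\ref{fact:config}. Let $I$ consist of the first $\lfloor Kn/(3d)\rfloor$ vertices outside $H$, or all of them if there are fewer, and expose $I$. Let $Y$ consist of the vertices outside $H\cup I$ with at most $K$ edges to $I$, and expose $Y$. Apply Lemma~\ref{lem:plant} once, with $\eta=1/(100K)$ and $\Delta=1.1d$, and condition on simplicity. As before, the resulting $\mathcal P_n$ is indistinguishable from $\mathcal G_n$ and is good w.h.p.

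For a good graph and large $d$,
\[
|Y|\ge0.99n-|I|-\frac{1.1d\,|I|}{K+1}\ge\frac n2 .
\]
W.h.p.\ $|S|\ge Kn/(6d)-o(n)$, and at least $0.99\,n/(2(K+1))-o(n)$ vertices of $U$ have no neighbor in $S$. For large $d$, both numbers exceed $n/(7\sqrt d)$.
\end{proof}

\appendix
\section{Deferred details on random graphs}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:config}]
For $d$-regular graphs, attach $d$ half-edges to each vertex and split them uniformly into equal blocks $A_1$ and $B_1$. A uniform completion is a uniform perfect matching of the half-edges. This is the configuration model. It is simple with probability tending to $e^{-(d^2-1)/4}$, and is then a uniform $d$-regular graph \cite{Bol80}.

For $G(n,d/n)$, put $\lambda=d/(n-d)$. Draw a Poisson number, with mean $\lambda n^2/2$, of independent uniform pairs in $[n]^2$. Let $A_1$ consist of their first entries and $B_1$ of their second entries. Re-pairing by a uniform bijection does not change the law of the pairs. Thus the edge multiplicities are independent Poisson variables, with mean $\lambda$ for distinct vertices and $\lambda/2$ for loops. The multigraph is simple with probability tending to $e^{-d/2-d^2/4}$. Given that it is simple, each edge is present independently with probability $\lambda/(1+\lambda)=d/n$.
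\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:good}]
For regular graphs, $H$ is empty, and Friedman's theorem \cite{Fri08} gives $\|A'-\frac dnJ\|\le2\sqrt{d-1}+o(1)$ w.h.p.

In $G(n,d/n)$, a vertex lies in $H$ with probability at most $e^{-d/300}$, and $\Var|H|=O(n)$. So for large $d$, w.h.p.\ $|H|\le n/(3d^2)$. The probability that some set of $s\le n/(3d^2)$ vertices spans at least $2s$ edges is at most
\[
\sum_{1\le s\le n/(3d^2)}\Big(\frac{en}s\Big)^s\Big(\frac{esd}{4n}\Big)^{2s}=\sum_{1\le s\le n/(3d^2)}\Big(\frac{e^3d^2s}{16n}\Big)^s=o(1).
\]
Hence w.h.p.\ $G[H]$ is $3$-degenerate.

Finally, \cite[Theorem 1.1]{LLV17} shows that the following holds with probability at least $1-1/n$. Reduce arbitrarily the weights of the edges that touch any set of at most $10n/d$ vertices, and let $d'$ be the resulting maximum degree. Then the resulting adjacency matrix is within $O(\sqrt d+\sqrt{d'})$, in spectral norm, of the expected adjacency matrix $\frac dn(J-\mathrm{Id})$. Applying this to $H$, with $d'\le1.1d$, gives the norm bound.
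\end{proof}

\end{document}
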